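\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Spec}{Spec}

\title{On the unirationality of supersingular K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic $p\geq 5$, we prove that every supersingular K3 surface of Artin invariant at most $9$ is unirational. This settles Artin's conjecture for elliptic K3 surfaces with a section, and its analogue for Enriques surfaces, in these characteristics.
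\end{abstract}

\maketitle

A K3 surface $X$ over an algebraically closed field of characteristic $p$ is \emph{supersingular} if its Picard number is $22$. Artin showed in \cite{artin} that the discriminant group of $\NS(X)$ is then $(\mathbb Z/p)^{2\sigma}$ for an integer $1\leq\sigma\leq 10$, now called the Artin invariant, and conjectured that $X$ is unirational. For $p\geq 7$, apart from special examples, unirationality has been available only for $\sigma\leq 2$, where $X$ is a Kummer surface \cite{ogus}, \cite{shioda2}. We obtain it for every value of $\sigma$ but the last.

\begin{theorem}
Let $k$ be an algebraically closed field of characteristic $p\geq 5$. Every supersingular K3 surface over $k$ of Artin invariant $\sigma\leq 9$ is unirational. In particular, an elliptic K3 surface with a section is unirational if and only if it is supersingular.
\end{theorem}

That unirational K3 surfaces are supersingular is due to Shioda \cite{shioda1}. The surfaces with $\sigma\leq 9$ depend on eight moduli, out of nine for all supersingular K3 surfaces. Our method does not reach $\sigma=10$, and we leave the conjecture open in that case.

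\medskip

Let $X$ be supersingular with $\sigma\leq 9$. An even indefinite lattice splits off a hyperbolic plane when its rank exceeds by at least three the number of generators of its discriminant group \cite[Corollary 1.13.5]{nikulin}. This applies to $\NS(X)$. As $p\geq5$, there is therefore an elliptic fibration $X\to\mathbb P^1$ with a section \cite[Chapter 11]{huybrechts}. Its generic fiber is an elliptic curve $E$ over $K=k(s)$.

We will cover $X$ by rational curves coming from a moving family of torsors under $E$. The family is provided by two classical facts.

\begin{itemize}
\item[(B1)] For every field $L\supset k$, restriction to the generic fiber and the Hochschild--Serre sequence give a homomorphism $\Br(X_L)\to H^1(L(s),E)$, functorial in $L$. When $L$ is algebraically closed, this is an isomorphism onto the group $\Sha(E/L(s))$ of torsors which are trivial over the henselization at each closed point of $\mathbb P^1_L$ \cite[Section 4]{brauer}.

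\item[(B2)] There is a perfect algebraic group over $k$, with identity component the perfection of $\mathbb G_a$, whose group of points in any algebraically closed field $\Omega\supset k$ is $H^2_{\mathrm{fl}}(X_\Omega,\mu_p)$, functorially in $\Omega$. See \cite[Sections 3--4]{artin}, \cite{milne}, and also \cite[Section 2]{twistor}.
\end{itemize}

\noindent The kernel of $H^2_{\mathrm{fl}}(X_\Omega,\mu_p)\to\Br(X_\Omega)$ is the finite group $\NS(X)/p$. We thus have an $\Aut(\Omega/k)$-equivariant homomorphism with finite kernel
\begin{equation}\label{family}
\Omega\hookrightarrow H^2_{\mathrm{fl}}(X_\Omega,\mu_p)\longrightarrow \Sha(E/\Omega(s)).
\end{equation}

We concentrate on the case $\sigma=9$, from which the others will be deduced at the end. Take a variable $t$, let $\Omega$ be an algebraic closure of $k(t)$, and let $L\subset\Omega$ be the perfect closure of $k(t)$. Set
$$G=\Gal(\Omega/L),\qquad F=\Omega(s).$$
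The element $t\in\Omega$ defines a $G$-invariant class in $H^2_{\mathrm{fl}}(X_\Omega,\mu_p)$. Since $H^i_{\mathrm{fl}}(X_\Omega,\mu_p)=0$ for $i=0,1$, the Hochschild--Serre sequence descends this class to $X_L$. By (B1) we get an $E$-torsor
$$C\ \text{ over }\ L(s),$$
whose class is killed by $p$. The class $c\in\Sha(E/F)$ of $C_F$ is the image of $t$ under \eqref{family}. The translations $t\mapsto t+a$, $a\in k$, extend to automorphisms of $\Omega$, so
\begin{equation}\label{orbit}
\text{the orbit of $c$ under $\Aut(\Omega/k)$ is infinite.}
\end{equation}
In particular $c\neq0$.

Let $Y_L\to\mathbb P^1_L$ be the minimal regular model of $C$. As $L$ is perfect, $Y=Y_L\otimes_L\Omega$ is the minimal model of $C_F$. Any closed point $P\in C$ of degree $p$ determines a finite morphism
\begin{equation}\label{phi}
\phi:C\to E_{L(s)}=\Pic^0_C,\qquad x\mapsto\mathcal O_C(px-P),
\end{equation}
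which satisfies $\phi(x+e)=\phi(x)+pe$ for $e\in E$.

\begin{proposition}
Suppose $\sigma=9$. Then $Y_L$ contains a curve isomorphic to $\mathbb P^1_L$ which has degree $p$ over the base. If $P\in C$ is its generic point, the composition
$$P\longrightarrow C\xrightarrow{\ \phi\ }E_{L(s)}\longrightarrow X$$
is dominant.
\end{proposition}

\noindent The case $\sigma=9$ of the theorem follows at once. The residue field of $P$ is a rational function field $L(u)$, and dominance gives an embedding over $k$
$$k(X)\hookrightarrow L(u)=\bigcup_{n\geq0}k\bigl(t^{1/p^n},u\bigr).$$
Being finitely generated, $k(X)$ lands in one of the fields on the right.

\medskip

The proof of the proposition begins with the geometry of a single torsor. The first assertion below is well known, see \cite{artin}, \cite{liedtke}, \cite{twistor}. We recall its proof because the second assertion depends on it.

\begin{lemma}[Twists]
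Let $X\to\mathbb P^1$ be a supersingular elliptic K3 surface with a section and generic fiber $E/K$, over any algebraically closed field of characteristic $p\geq5$. Let $Y\to\mathbb P^1$ be the minimal model of a nontrivial torsor in $\Sha(E/K)$, and let $f$ be its fiber class. Then:
\begin{itemize}
\item[(1)] $Y$ is a supersingular K3 surface with the same fibers as $X$, and $\sigma(Y)=\sigma(X)+1$.
\item[(2)] $Y$ contains a smooth rational curve $R$ with $R\cdot f=p$.
\end{itemize}
\end{lemma}

\begin{proof}
By uniqueness of minimal models, $X$ and $Y$ are isomorphic \'etale locally over $\mathbb P^1$. They have the same fibers and the same Euler number, and the canonical bundle formula shows that $Y$ is a K3 surface.

Consider the lattice $W_Y=f^\perp/\mathbb Zf$ and its sublattice $\Lambda$ spanned by the fiber components. Since $\Br(K)=0$, restriction to the generic fiber gives an exact sequence
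\begin{equation}\label{frame}
0\to\Lambda\to W_Y\to E(K)\to0.
\end{equation}
Projecting orthogonally away from $\Lambda$ induces on $E(K)$ the negative of the N\'eron--Tate pairing, whether or not the fibration has a section \cite{gordon}, \cite{hriljac}. Hence
$$|\disc W_Y|=|\disc\Lambda|\cdot\frac{\operatorname{Reg}(E/K)}{|E(K)_{\mathrm{tors}}|^2}.$$
The same applies to $X$, for which $\NS(X)$ is the sum of $W_X$ and a hyperbolic plane. So $W_Y$ has rank $20$ and discriminant $p^{2\sigma(X)}$, and $Y$ is supersingular.

Write $f\cdot\NS(Y)=d\mathbb Z$. We have $d>1$, since a genus one curve with a divisor of degree one has a rational point. As $f$ is primitive, $f/d$ has order $d$ in the discriminant group, which is killed by $p$. Thus $d=p$ and
$$|\disc\NS(Y)|=p^2\,|\disc W_Y|=p^{2\sigma(X)+2}.$$
This proves (1).

The bound $\sigma(Y)\leq10$ now shows that $\disc W_Y$ divides $p^{18}$. The intersection form on $W_Y/pW_Y$ therefore has rank at least two, and $f^\perp$ has a sublattice $N$ of rank two which is nondegenerate modulo $p$. Choose $D_0$ with $D_0\cdot f=p$. A quadratic polynomial in two variables over $\mathbb F_p$ with nondegenerate leading part takes every value. So there is $\ell\in N$ with $(D_0+\ell)^2\equiv-2$ modulo $p$, and hence modulo $2p$, the lattice being even. Adding $f$ changes this square by $2p$. Consequently there are classes $D$ with
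$$D^2=-2,\qquad D\cdot f=p.$$

All such classes are effective by Riemann--Roch. Take one of least degree with respect to a fixed ample class. An effective divisor in this class has a component $R$ with $D\cdot R<0$. Then $R^2<0$, so $R$ is a smooth rational curve. If $R$ lay in a fiber, the reflected class $D+(D\cdot R)R$ would contradict minimality. Hence $0<R\cdot f\leq p$, and equality holds because $d=p$.
\end{proof}

We return to the setting of the proposition. The assumption $\sigma=9$ means that the intersection form on $W_X/pW_X$ has rank exactly two. Three simple roots of $\Lambda$ would span a lattice $A_1^3$, $A_1\oplus A_2$ or $A_3$, whose discriminant is prime to $p$. Thus $\Lambda$ has rank at most two, and for both $X$ and $Y$:
\begin{equation}\label{fibers}
\begin{gathered}
\text{the singular fibers have types among $\mathrm I_1,\mathrm I_2,\mathrm I_3,\mathrm{II},\mathrm{III},\mathrm{IV}$,}\\
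\text{and at most two of them are reducible.}
\end{gathered}
\end{equation}

The lemma, applied over $\Omega$, gives a smooth rational curve $R\subset Y$ of degree $p$ over the base. To descend it to $L$, we check that $G$ acts trivially on $\NS(Y)$. The action fixes $f$ and is trivial on $\NS(Y)/f^\perp$. It is trivial on $E(F)$, because $\NS(X_\Omega)=\NS(X)$ forces $E(F)=E(K)$.

It remains to look at the components of a reducible fiber, which lies over a point $v\in\mathbb P^1(k)$. Let $M$ be the henselization of $L(s)$ at $v$, and $M'=M\otimes_L\Omega$. As $C(M')\neq\emptyset$, the class of $C_M$ belongs to the subgroup $H^1(G,E(M'))$ of $H^1(M,E)$. The components of the fiber of $Y$ all have multiplicity one. They form a torsor under the component group $\Phi$ of $E$ at $v$, obtained by pushing out $C(M')$ along $E(M')\to\Phi$. Since $X$ is defined over $k$, the group $G$ acts trivially on $\Phi$. Its action on the components is therefore given by the image of $[C_M]$ in
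$$H^1(G,\Phi)=\Hom(G,\Phi).$$
This image is killed by $p$, and $|\Phi|\leq3$, so it vanishes.

By \eqref{frame}, $G$ acts on $\NS(Y)$ by unipotent automorphisms. It acts through a finite quotient, so the action is trivial. The curve $R$ is the only effective divisor in its class, hence descends to a smooth curve of genus zero on $Y_L$. As $L$ is algebraic over $k(t)$, Tsen's theorem identifies this curve with $\mathbb P^1_L$. The first assertion of the proposition is proved.

\medskip

For the second assertion, we need to know that the moving torsor is not split by a fixed cover of the base.

\begin{lemma}[Constant covers]
Let $K'/K$ be a finite extension. Assume that it is separable, or that $K'=K^{1/p}$ and $E$ is ordinary. Then $C$ has no point over the field $F'=K'\otimes_KF$.
\end{lemma}

\begin{proof}
The classes in $\Sha(E/F)$ which are split by $F'$ form a subgroup stable under $\Aut(\Omega/k)$. By \eqref{orbit}, it suffices to show that this subgroup is finite.

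In the separable case, let $F''$ be a Galois closure of $F'/F$, with group $\Delta$ of order $n$, and let $A=E(F'')$. Our subgroup lies in $H^1(\Delta,A)$. By the Lang--N\'eron theorem \cite{conrad}, $A$ is an extension of a finitely generated group by the $\Omega$-points of an abelian variety. Thus $A[n]$ and $A/nA$ are finite, so multiplication by $n$ on $H^1(\Delta,A)$ has finite kernel. This map is also zero, and $H^1(\Delta,A)$ is finite.

In the other case $F'=F^{1/p}$. Let $\mathcal E\to B$ be the restriction of $X_\Omega\to\mathbb P^1_\Omega$ to the open set where the fibers are smooth and ordinary. Let $\mathcal N$ be the kernel of the relative Frobenius of $\mathcal E$. Through its minimal model, a class in $\Sha(E/F)$ extends to an $\mathcal E$-torsor $\mathcal C\to B$. If the class is split by $F^{1/p}$, the Frobenius twist $\mathcal C^{(p)}\to B$ has a rational section, and hence a section. The preimage of this section under $\mathcal C\to\mathcal C^{(p)}$ is an $\mathcal N$-torsor inducing $\mathcal C$. So we only need $H^1_{\mathrm{fl}}(B,\mathcal N)$ to be finite.

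The group scheme $\mathcal N$ becomes $\mu_p$ on a finite \'etale cover $B'\to B$ of degree dividing $p-1$. This degree being prime to $p$, the group $H^1_{\mathrm{fl}}(B,\mathcal N)$ injects into $H^1_{\mathrm{fl}}(B',\mu_p)$. The latter is an extension of $\Pic(B')[p]$ by $\mathcal O(B')^*/\mathcal O(B')^{*p}$. Both groups are finite for a smooth curve over an algebraically closed field.
\end{proof}

Let $F(P)$ denote the function field of $R$, an extension of $F$ of degree $p$. We prove dominance in three steps.

\medskip

\noindent\emph{Step 1: $F(P)/F$ is separable.} Otherwise $F(P)=F^{1/p}$, and $C$ has a point over this field. By the last lemma, $E$ is then a supersingular elliptic curve. Its $j$-invariant is constant, so there are no multiplicative fibers.

Write $\pi:Y\to\mathbb P^1$ for the fibration. Since $\pi|_R$ is purely inseparable, $R$ meets each fiber in a single point, with multiplicity $p$. Moreover, $d\pi$ induces a map to the conormal bundle
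$$\pi^*\omega_{\mathbb P^1}|_R\longrightarrow\mathcal O_Y(-R)|_R,$$
which vanishes exactly where $R$ passes through a singular point of a fiber. The two line bundles have degrees $-2p$ and $2$, so there are $2p+2$ zeros, counted with multiplicity. A smooth curve through an ordinary cusp meets it with multiplicity at most three. Hence no zero lies on a fiber of type II. By \eqref{fibers}, there is a zero of order at least $p+1$ at the singular point of a fiber of type III or IV.

Choose formal coordinates $x,y$ at this point with $R=\{y=0\}$. The pullback of a local parameter on the base takes the form
$$g=a(x)+b(x)\,y+h(x,y)\,y^2,$$
where $a'=0$, $\operatorname{ord}a=p$ and $\operatorname{ord}b\geq p+1$. Then $g$ and its partial derivatives all lie in the ideal $(y,x^p)$, so
$$\dim_\Omega\Omega[[x,y]]/(g,g_x,g_y)\geq p\geq5.$$
But this dimension is $3$ for the tacnode of type III, and $4$ for the ordinary triple point of type IV. This is a contradiction.

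\medskip

\noindent\emph{Step 2: $\phi(P)$ is not an $F$-rational point of $E$.} By Step 1, $P$ splits over a separable closure $F^s$ into distinct points $P_1,\dots,P_p$. Suppose that they have the same image under $\phi$. Then $p(P_i-P_j)=0$ for all $i,j$. It follows that $H=E(F^s)[p]$ has order $p$, and that the $P_i$ form one orbit of $H$.

The isogeny $E\to E/H$ is \'etale and defined over $F$. Its dual is inseparable of degree $p$, so it is the Frobenius, and
$$j(E)=j(E/H)^p.$$
All poles of $j(E)$ thus have order divisible by $p$. By \eqref{fibers}, there are no poles. Hence $j(E)$ is constant and every singular fiber has type II, III or IV. Their Euler numbers are at most $4$ and add up to $24$, so there are at least six singular fibers.

Now $E_F$ is the twist of an ordinary elliptic curve $E_0/\Omega$ by a character
$$\chi:\Gal(F^s/F)\to\Aut(E_0),$$
which is ramified at each singular fiber. The Galois group acts on $H\simeq E_0(\Omega)[p]$ through $\chi$. An automorphism $\zeta\neq1$ of $E_0$ acts nontrivially on $H$, since $1-\zeta$ has degree at most $4$.

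At each singular fiber, some element of inertia therefore permutes the $P_i$ by an affine transformation of $\mathbb F_p$ with nontrivial linear part. Such a transformation has one fixed point, and so at most $(p+1)/2$ orbits. Each singular fiber then contributes at least $(p-1)/2$ to the ramification divisor of $R\to\mathbb P^1$. As $R$ is rational, the Riemann--Hurwitz formula gives
$$2p-2\geq6\cdot\frac{p-1}{2},$$
which is absurd.

\medskip

\noindent\emph{Step 3: $P\to X$ is dominant.} The image of $P$ lies on the generic fiber $E\subset X$. If it is not the generic point, it is a closed point of $E$, whose residue field $K'$ is finite over $K$. The residue field of $\phi(P)$ on $E_F$ is then $F'=K'\otimes_KF$, and
$$F\subset F'\subset F(P).$$
Step 2 excludes $F'=F$. Since $p$ is prime, $F'=F(P)$. Thus $K'/K$ is separable by Step 1, and $C$ has a point over $F'$. This contradicts the lemma on constant covers, and completes the proof of the proposition.

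\medskip

We finally treat $\sigma\leq8$, by descending induction on $\sigma$. Choose an elliptic fibration with a section on $X$. Taking $\Omega=k$ in \eqref{family}, we see that $\Sha(E/K)$ is nonzero. The lemma on twists produces a supersingular K3 surface $Y$ over $k$ of Artin invariant $\sigma+1$, with a multisection of degree $p$. The formula in \eqref{phi} defines a dominant rational map $Y\dashrightarrow X$. Since $Y$ is unirational by induction, so is $X$.

The same lemma shows that a supersingular elliptic K3 surface with a section satisfies $\sigma+1\leq10$. This gives the last assertion of the theorem. \qed

\bigskip

\begin{remark}
Continuous families of torsors over a supersingular elliptic K3 surface were discovered in \cite[Section 4]{artin}. Their use for unirationality is due to Liedtke \cite{liedtke}, see also \cite{lieblich}. The proof of the full conjecture claimed in \cite{liedtke} required purely inseparable multisections, and Bragg and Lieblich \cite{perfect} showed that these do not exist in general. Step 1 is a statement of the same kind as theirs. Here the separability of $R$ is what makes its image in $X$ move.

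The idea of mapping rational multisections of Tate--Shafarevich twists to a given K3 surface goes back to Bogomolov and Tschinkel \cite{bt}, and was carried to positive characteristic by Tayou \cite{tayou}. Those papers obtain infinitely many rational curves from twists of growing order. Above, the order stays equal to $p$ while the twist varies along a line.
\end{remark}

\begin{remark}
In small characteristic, the conjecture was previously proved for $p=2$, for $p=3$ and $\sigma\leq6$ \cite{rs1}, \cite{rs2}, and for $p=5$ and $\sigma\leq3$ \cite{ps}. Our argument uses $p\geq5$ and adds nothing when $p=3$.

An elliptic fibration on a surface with $\sigma=10$ has no section, and corresponds to a nonzero class in the group $\Sha$ of its Jacobian. The map \eqref{phi} takes values in the Jacobian and not in this torsor. This is why such surfaces are not covered.
\end{remark}

\begin{remark}
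The intersection form on $\NS(X)/p$ has rank $22-2\sigma$. For $p\geq5$, the theorem therefore applies to every supersingular $X$ for which $\NS(X)$ contains a sublattice of rank at least three and discriminant prime to $p$. For example, if a K3 surface over a number field has geometric Picard number at least three, then all but finitely many of its supersingular reductions are geometrically unirational.

The K3 cover of an Enriques surface has such a sublattice, of rank ten and discriminant $\pm2^{10}$. Conversely, a dominant morphism from a smooth projective rational surface to an Enriques surface lifts to the K3 cover, because the source is simply connected. Hence in characteristic $p\geq5$, an Enriques surface is unirational if and only if its K3 cover is supersingular.
\end{remark}

\end{document}
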